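\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
{\theoremstyle{definition}
\newtheorem{remark}{Remark}}
\def\ZZ{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\Var{\mathrm{Var}}
\def\Cov{\mathrm{Cov}}
\def\Ent{\mathrm{Ent}}
\def\cV{\mathcal{V}}
\def\cO{\mathcal{O}}
\def\cA{\mathcal{A}}
\def\cG{\mathcal{G}}
\def\La{\Lambda}
\def\ep{\varepsilon}
\def\wh{\widehat}

\title[A CLT for dimers with random weights]{A central limit theorem for the planar dimer model with random weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the free energy of the dimer model with independent, identically distributed edge weights, on a square or a torus of side $L$, has variance asymptotic to $\sigma^2L^2$ with $\sigma>0$, and is asymptotically Gaussian. This holds at every positive temperature, for every non-degenerate law with finite variance. The proof uses no decay of correlations. It combines a bound on the number of infinite lines in the superposition of two dimer covers with an estimate on monomer correlations and an argument of Aizenman--Wehr type.\\

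\noindent{\bf Keywords:} dimer model, quenched disorder, central limit theorem, Efron--Stein decomposition, cluster swapping.
\end{abstract}

\section{Introduction}

\subsection{Motivation and main results}

Let $L\ge4$ be even, and let $G_L$ be either the square grid on $\{1,\dots,L\}^2$ or the torus on the same vertices. A \emph{dimer cover} is a perfect matching. Attach to the edges independent copies $w_e$ of a real random variable $\xi$, write $w(M)=\sum_{e\in M}w_e$, and set
\[
Z_L=\sum_{M}e^{w(M)},\qquad F_L=\log Z_L,\qquad \mu_w(M)=e^{w(M)}/Z_L,
\]
the sum running over the dimer covers of $G_L$. This is the \emph{random dimer model}, and $F_L$ is its free energy. Physicists use it as a lattice model for an array of vortex lines in a disordered plane, see e.g.\ \cite{ZLH}.

Central limit theorems are known for the disordered \emph{monomer--dimer} model, in which vertices may be left uncovered \cite{DK,LS}. The monomers are essential there, because they make correlations decay. Without them the model is critical even for constant weights, and to our knowledge the following question has remained open.

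\medskip
\noindent{\bf Problem.} Is $F_L$ asymptotically Gaussian, and does $\Var(F_L)/L^2$ converge?
\medskip

Two facts indicate where the difficulty lies.
\begin{itemize}
\item[(i)] Since $\partial F_L/\partial w_e=\mu_w(e\in M)\in[0,1]$, the Efron--Stein inequality gives $\Var(F_L)=O(L^2)$. The same derivative bound holds on a long cycle, where the free energy is not asymptotically Gaussian (Section~\ref{s:rem}).
\item[(ii)] The free energy is not additive up to a boundary term. Changing the dimers along the boundary of a box of side $a$ can freeze the box, and change its free energy by an amount of order $a^2$.
\end{itemize}

Our main result answers both parts of the problem.

\begin{theorem}\label{t:main}
Assume that $0<\Var(\xi)<\infty$. There is $\sigma\in(0,\infty)$, depending only on the law of $\xi$, such that, both on the square and on the torus, as $L\to\infty$ through even integers,
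\[
\frac{\Var(F_L)}{L^2}\to\sigma^2\qquad\text{and}\qquad \frac{F_L-\EE F_L}{L}\overset{d}{\to}N(0,\sigma^2).
\]
\end{theorem}

\begin{remark}
(1) Replacing $\xi$ by $\beta\xi$ gives the result at every inverse temperature $\beta\in(0,\infty)$. The law of $\xi$ may be discrete. The ground state energy, which corresponds to $\beta=\infty$, is not covered.

(2) On the square, $Z_L$ is the modulus of the determinant of the Kasteleyn matrix \cite{Kas}. Theorem~\ref{t:main} is thus also a central limit theorem for the log-determinant of a two-dimensional random hopping operator at zero energy.

(3) The proof shows that $F_L$ is close in $L^2$, on the scale $L$, to a sum of independent functions of boxes of fixed size.
\end{remark}

\subsection{Discussion}

For the monomer--dimer model, Gaussian fluctuations were obtained by Dey and Krishnan \cite{DK} on cylinder graphs, by Lam and Sen \cite{LS} on graphs of bounded degree, and by Krishnan and Ray \cite{KR} for the ground state on $\ZZ^d$. The rigorous work on planar dimers with disorder that we know of exploits additional structure. The weights are either layered \cite{BPZ,MT} or have a special integrable Gamma law on the Aztec diamond \cite{DVP}.

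The closest result in method is the recent criterion of Su \cite{Su}, which gives central limit theorems for the planar travelling salesman and matching problems. It builds on two earlier ideas. Aizenman and Wehr \cite{AW} observed that, in the plane, Gaussian fluctuations in a box are incompatible with a bound of the order of its perimeter. Chatterjee \cite{Ch} used an orthogonal expansion to find a scale at which interactions are weak. The way in which Section~\ref{s:dec} combines these ideas is that of \cite{Su}.

Su's criterion assumes that the global and the local effect of resampling a box differ by at most a constant times its side, up to a smaller error in $L^2$. In view of (ii), no such bound is available for dimers, and most of our work goes into finding a substitute. It has two parts.
\begin{itemize}
\item[(a)] Take two covers sampled in environments that agree in a large region. Near a typical point of that region, they differ by finite cycles and by at most two long lines (Theorem~\ref{t:lines}). The proof adapts the cluster swapping of Sheffield \cite{Sh}, and the counting argument of Burton and Keane \cite{BK}, to random weights.
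\item[(b)] Cutting such a line creates monomers. Their correlations are controlled by a potential whose gradient has bounded mean (Lemma~\ref{l:mono}). The switching inequalities behind this are of the type used by Heilmann and Lieb \cite{HL} and by Kuo \cite{Kuo}.
\end{itemize}
The resulting perimeter bound holds only with high probability, and has a random constant. We therefore also have to show that this constant is essentially determined outside the box.

\medskip
Section~\ref{s:prel} collects the tools and states Theorem~\ref{t:lines}. Theorem~\ref{t:main} is proved in Section~\ref{s:proof}, and Section~\ref{s:rem} comments on its scope. The Appendix contains the proof of Theorem~\ref{t:lines}.

\medskip
Adding a constant to $\xi$ adds a constant to $F_L$, so we assume that $\EE\xi=0$. The letters $c,C$ denote positive constants depending only on the law of $\xi$.

\section{Preliminaries}\label{s:prel}

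\subsection{Functions of independent weights}

For a square-integrable function $X$ of independent weights, and a set $A$ of these weights, put $\cV_A(X)=\EE[\Var(X\mid w_{A^c})]$. If $A$ is the disjoint union of sets $A_i$, write
\begin{equation}\label{e:dec}
X-\EE[X\mid w_{A^c}]=\sum_iY_i+R,\qquad Y_i=\EE[X\mid w_{A^c},w_{A_i}]-\EE[X\mid w_{A^c}].
\end{equation}
The terms are orthogonal, and
\begin{equation}\label{e:es}
0\le\EE R^2\le\sum_i\cV_{A_i}(X)-\cV_A(X).
\end{equation}
Indeed, in the Efron--Stein decomposition \cite{ES}, a component that involves $k\ge1$ of the sets $A_i$ is counted $k-1$ times on the right, and belongs to $R$ exactly when $k\ge2$. In particular $\cV_A$ is subadditive in $A$, and $\cV_A(X)\le C|A|$ if $X$ is $2$-Lipschitz in each weight.

We shall also use the following fact. If $(X_t)$ is a family of at most $2^{4n}$ functions of $2n^2$ weights, each $1$-Lipschitz in each weight, then
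\begin{equation}\label{e:max}
\EE\max_t|X_t-\EE X_t|=o(n^2),
\end{equation}
uniformly over such families. To see this, truncate the weights at level $K$. This changes every $X_t$ by at most $\sum_e|w_e|1_{|w_e|>K}$. After truncation, the bounded differences inequality gives the bound $CKn^{3/2}$.

\subsection{Heights and local entropy}

A \emph{box} is a translate of $\La_n=\{1,\dots,n\}^2$. An edge is \emph{inner} to a box if both its endpoints are in the box, and \emph{outward} if exactly one is. We write $E(\La)$ for the set of edges whose left or lower endpoint lies in $\La$. A partition into boxes thus induces a partition of the edges.

Colour $\ZZ^2$ as a chessboard. A dimer cover has a \emph{height function} $h$ on the faces. On crossing an edge with its black endpoint on the left, $h$ increases by $1$ if the edge is vacant, and decreases by $3$ otherwise. We fix $h$ modulo $4$ at one face. The following facts are classical \cite{Th,CKP}.
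\begin{itemize}
\item[(H1)] The maximum and the minimum of two height functions are height functions.
\item[(H2)] Call a face \emph{outer} to a box if one of its corners is outside the box. Among the height functions equal to $h$ on the outer faces there are a largest one $h^+$ and a smallest one $h^-$. Up to an absolute constant,
\[
h^+(f)=\min_{f'}\big(h(f')+2\|f-f'\|_\infty\big),\quad h^-(f)=\max_{f'}\big(h(f')-2\|f-f'\|_\infty\big),
\]
with $f'$ ranging over the outer faces. The corresponding covers differ only on inner edges.
\item[(H3)] Give each dimer the type $N,S,E$ or $W$, according to its direction from its black endpoint. If the types have frequencies $p_N,p_S,p_E,p_W$, which sum to one, then the mean gradient $s$ of $h$ satisfies $|s_1|=2|p_N-p_S|$ and $|s_2|=2|p_E-p_W|$.
\end{itemize}

A \emph{pattern} on a box $\La$ is a set of inner and outward edges covering each vertex of $\La$ exactly once. Its weight is the exponential of the sum of $w_e$ over its inner edges. Let $Z^*_\La$ be the total weight of all patterns, and $\nu_\La$ the associated probability measure. A cover restricts to a pattern on $\La$. Writing $H(\cdot\,|\,\cdot)$ for relative entropy, let $\kappa_n(G_L)$ be the average of
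\[
\EE\,H\big(\mu_w|_\La\,\big|\,\nu_\La\big)
\]
over the translates $\La$ of $\La_n$ contained in $\{1,\dots,L\}^2$.

\begin{lemma}\label{l:ent}
For the square and for the torus,
\[
\lim_{n\to\infty}\limsup_{L\to\infty}\,n^{-2}\kappa_n(G_L)=0.
\]
\end{lemma}

\begin{proof}
Set $f_n=n^{-2}\EE\log Z^*_{\La_n}$ and $f=\limsup f_n$, which is finite. We have $F_L=\Ent(\mu_w)+\sum_ew_e\,\mu_w(e\in M)$, where $\Ent$ is Shannon entropy. Tile $G_L$ by translates of $\La_n$, leaving at most $CnL$ vertices uncovered. By subadditivity of entropy,
\[
F_L\le\sum_{\text{tiles }\La}\Big(\log Z^*_\La-H\big(\mu_w|_\La\,\big|\,\nu_\La\big)\Big)+\sum_{e\text{ inner to no tile}}|w_e|+CnL.
\]
Averaging over the $n^2$ offsets of the tiling gives
\[
\limsup_L\frac{\kappa_n(G_L)}{n^2}\le f_n+\frac Cn-\liminf_L\frac{\EE F_L}{L^2}.
\]
It remains to prove that $\liminf\EE F_L/L^2\ge f$. The square is a spanning subgraph of the torus, so it suffices to treat the square.

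Write $Z^*_{\La_n}=\sum_tZ^t$, where $t$ is the set of outward edges of the pattern. There are at most $2^{4n}$ such sets. By \eqref{e:max}, some deterministic $t$ satisfies $\EE\log Z^t\ge n^2f_n-o(n^2)$. Take a pattern with outward edges $t$, and reflect it repeatedly in the lines that separate the tiles. Each outward edge is fixed by the corresponding reflection, so we obtain a periodic cover $m$ of $\ZZ^2$.

The reflections exchange the colours. Hence $p_N=p_S$ and $p_E=p_W$ for $m$, and its height function $h_m$ is periodic, so that we can take $|h_m|\le Cn$. Let $h_0$ be the bounded height function of a periodic cover by $2\times2$ blocks that respects the boundary of the square, and let $h_0^\pm$ be as in (H2) for the square. Then $\max(h_0^-,\min(h_m,h_0^+))$ defines a cover of the square, which agrees with $m$ at distance more than $Cn$ from the boundary.

In each tile that lies so deep, we may replace the pattern by any other with the same outward edges. Since the law of the weights is invariant under reflections,
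\[
\liminf_L\frac{\EE F_L}{L^2}\ge\frac{\EE\log Z^t}{n^2}-\frac Cn\ge f_n-o(1).
\]
This proves the claim.
\end{proof}

\subsection{Lines in a pair of covers}

If $M,M'$ are covers of $\ZZ^2$, the components of $M\triangle M'$ are disjoint cycles and doubly infinite paths. We call the latter \emph{lines}. To \emph{swap} a component is to exchange the roles of $M$ and $M'$ along it.

Let $(w,M,M')$ be a translation invariant random triple on $\ZZ^2$, in which $w$ has independent entries distributed as $\xi$. Let $Q_n$ be the law of the inner weights of $\La_n$ together with two patterns that are, given the weights, independent with law $\nu_{\La_n}$. Let $H_n$ be the relative entropy, with respect to $Q_n$, of the restriction of $(w,M,M')$ to $\La_n$.

\begin{theorem}\label{t:lines}
If $H_n=o(n^2)$, then almost surely $M\triangle M'$ has at most two lines.
\end{theorem}

The proof is in the Appendix. We use the theorem through a local event. Write $B(x,\rho)=x+[-\rho,\rho]^2$. For $R>2a+1$, the restriction of $M\triangle M'$ to the edges inner to $B(x,R)$ consists of cycles and of paths ending on the boundary of that box. Let $\cO_{a,R}(x)$ be the event that at most two of these paths meet $B(x,2a)$. Under the assumption of Theorem~\ref{t:lines},
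\begin{equation}\label{e:O}
\lim_{R\to\infty}\PP\big(\cO_{a,R}(0)\big)=1\qquad\text{for every }a.
\end{equation}
Indeed, for large $R$ the box $B(0,R)$ contains every cycle that meets $B(0,2a)$, and the part of every line between its first and last visits to $B(0,2a)$.

\section{Proof of the main result}\label{s:proof}

\subsection{Monomers}

For a set $S$ of vertices of $G=G_L$, let $W(S)$ be the partition function of $G\setminus S$ divided by that of $G$. Below, $r,r'$ are black vertices and $b,b'$ are white ones. We have $W(r,b)>0$, because removing $r$ and $b$ from a Hamiltonian cycle leaves two paths with an even number of vertices.

\begin{lemma}\label{l:mono}
\begin{enumerate}
\item[(i)] For four distinct vertices,
\[
W(r,b,r',b')\le W(r,b)W(r',b')+W(r,b')W(r',b).
\]
\item[(ii)] There are numbers $g_e\ge|w_e|$ with $\sum_eg_e\le C(L^2+\sum_e|w_e|)$ such that, for every lattice path $\pi$ from $r$ to $b$,
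\[
\log W(r,b)\le\log2+\sum_{e\in\pi}g_e.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Superpose a cover of $G\setminus\{r,b,r',b'\}$ and a cover of $G$. The path of the symmetric difference that starts at $r$ ends at $b$ or at $b'$. Swapping it is a weight-preserving injection, which gives (i).

(ii) Superpose covers of $G\setminus\{r,b\}$ and of $G\setminus\{r',b'\}$. The path from $r$ now ends at $b$ or at $r'$, and swapping it gives
\[
W(r,b)W(r',b')\le W(r,b,r',b')+W(r',b)W(r,b').
\]
Suppose that $e=r'b$ is an edge. Adding it to a cover shows that $e^{w_e}W(r,b,r',b')\le W(r,b')$ and $e^{w_e}W(r',b)\le1$. Therefore
\begin{equation}\label{e:tri}
W(r,b)\,e^{w_{r'b}}\,W(r',b')\le2W(r,b').
\end{equation}
This also holds when $r=r'$ or $b=b'$, because $e^{w_e}W(r',b)\le1$.

Fix a black vertex $r_0$, and define
\[
\alpha(b)=\log W(r_0,b),\qquad \alpha(r)=\max_{b\sim r}\big(\alpha(b)+w_{rb}\big).
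\]
By \eqref{e:tri}, for all $r$ and $b$,
\begin{equation}\label{e:pot}
\log W(r,b)\le\log2+\alpha(b)-\alpha(r).
\end{equation}
For an edge $e=rb$, put $s_e=\alpha(r)-\alpha(b)-w_e\ge0$ and $p_e=\mu_w(e\in M)$. Then $p_e=e^{w_e}W(r,b)\le2e^{-s_e}$, so $p_es_e\le1$.

There is a fractional perfect matching $u$ with $u_e\ge1/10$ for every $e$. On the torus, take $u_e=1/4$. On the square, cut the grid into $2\times2$ blocks and average five fractional matchings. The first equals $1/2$ on the edges inside the blocks. The other four pair up adjacent blocks, in either direction and with either parity, and use the two edges joining each pair.

The sum $\sum_eu_e(s_e+w_e)=\sum_r\alpha(r)-\sum_b\alpha(b)$ is the same for all fractional perfect matchings, and $p$ is one of them. Hence
\[
\frac1{10}\sum_es_e\le\sum_ep_es_e+\sum_e(p_e-u_e)w_e\le2L^2+\sum_e|w_e|.
\]
Take $g_e=s_e+|w_e|$. This bounds the increment of $\alpha$ along $e$, so (ii) follows from \eqref{e:pot}.
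\end{proof}

The \emph{ring} of radius $\rho$ around $x$ is the connected subgraph induced by the vertices at $\ell^\infty$ distance $\rho$ or $\rho+1$ from $x$. Define
\[
X_w(x,\rho)=\max_{e}|w_e|+\max_{r,b}\log^+W(r,b),\qquad K_w(x,a)=\frac1{a^2}\sum_{\rho=a+1}^{2a}X_w(x,\rho),
\]
the maxima being over the edges and vertices of this ring. We consider only those $a$ for which $B(x,2a+1)\subset\{1,\dots,L\}^2$.

By Lemma~\ref{l:mono}(ii), $K_w(x,a)$ is at most $1$ plus $C$ times the average of $g$ over $B(x,2a+1)$. The Hardy--Littlewood maximal inequality gives
\begin{equation}\label{e:HL}
\EE\,\#\big\{x:\ \max_aK_w(x,a)>T\big\}\le CL^2/T,\qquad T\ge2.
\end{equation}
Moreover, changing weights inside $B(x,a)$ by a total amount $U$ changes each $\log W$ by at most $2U$. It therefore changes $K_w(x,a)$ by at most $2U/a$.

\subsection{A bound of the order of the perimeter}

Let $G,G'$ be two of our graphs, possibly of different sizes, with free energies $F,F'$. Identify a box $\La$ of $G$ with a box of $G'$, and suppose that their weights $w,w'$ agree on $E(\La)$. Let $a\ge2$, $R>2a+1$ and $B(x,R)\subset\La$, and put $B=x+\La_a$.

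Let $\wh w,\wh w'$ be obtained from $w,w'$ by replacing the weights on $E(B)$ by the same new values. Set
\[
\Delta=F(w)-F'(w'),\quad \wh\Delta=F(\wh w)-F'(\wh w'),\quad q=(\mu_w\otimes\mu_{\wh w'})\big(\cO_{a,R}(x)\big).
\]

\begin{lemma}\label{l:per}
We have
\[
\Delta-\wh\Delta\le4a\big(K_{\wh w}(x,a)+K_{w'}(x,a)\big)+C\log a+\log(1/q).
\]
\end{lemma}

\begin{proof}
Choose $\rho\in\{a+1,\dots,2a\}$ such that
\[
X:=X_{\wh w}(x,\rho)+X_{w'}(x,\rho)\le a\big(K_{\wh w}(x,a)+K_{w'}(x,a)\big).
\]
Let $(M,M')\in\cO_{a,R}(x)$. For each of the at most two paths that meet $B(x,\rho)$, delete the edge by which it first enters $B(x,\rho)$ and the edge by which it last leaves. These edges form a set $D$ of at most four edges of the ring.

After the deletion, every component of the symmetric difference that meets $B(x,\rho)$ is a cycle, or a path between endpoints of deleted edges, and lies in $\La$. Swap all these components. We obtain matchings $N$ of $G$ and $N'$ of $G'$. Each of them misses at most four vertices, all in the ring, with equally many of each colour.

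On $E(B)$ we have $N=M'$ and $N'=M$. All other swapped edges have the same weight in the two graphs. Hence
\[
w(M)+\wh w'(M')=\wh w(N)+w'(N')+w(D).
\]
The pair $(M,M')$ can be recovered from $(N,N')$, the set $D$, and the knowledge of which cover contained each edge of $D$. There are at most $(Ca)^{12}$ choices for these data and for the missed vertices.

By Lemma~\ref{l:mono}(i), removing the missed vertices multiplies a partition function by at most $2\exp(2\max\log^+W(r,b))$, the maximum being over the ring. Summing over $(M,M')$ gives
\[
q\,e^{F(w)+F'(\wh w')}\le4(Ca)^{12}e^{4X}\,e^{F(\wh w)+F'(w')},
\]
which is the claim.
\end{proof}

\subsection{Decoupling}\label{s:dec}

Let $G=G_L$, and let $G'$ be the torus of side $2\ell$. For a position $y$ with $y+\La_\ell\subset\{1,\dots,L-1\}^2$, identify $\La=y+\La_\ell\subset G$ with $\La_\ell\subset G'$. Let $w,w'$ agree on $E(\La)$ and be otherwise independent, and put $\Delta=F(w)-F'(w')$. Denote by $\delta(\ell,L)$ the average of $\ell^{-2}\cV_{E(\La)}(\Delta)$ over $y$.

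\begin{proposition}\label{p:dec}
If $\ell\to\infty$ and $L/\ell\to\infty$, then $\delta(\ell,L)\to0$.
\end{proposition}

\begin{proof}
It suffices to show that the lower limit is zero along any such sequence, so we may pass to subsequences freely. All limits and $o(1)$ terms refer to this sequence.

Choose $y$ uniformly, and then choose $x$ uniformly among the points of $\La$ at distance at least $\sqrt\ell$ from its complement. From now on, $\PP$ and $\EE$ include this choice. The density of $x$ with respect to the uniform law on $G$ is at most $1+o(1)$.

\smallskip
\noindent\emph{Step 1: the local limit.} Sample $(M,M')$ from $\mu_w\otimes\mu_{w'}$. Along a subsequence, the law of $(w,M,M')$ seen from $x$ converges to a translation invariant law on $\ZZ^2$. Relative entropy is additive over products, convex and lower semicontinuous. Hence the limit satisfies
\[
H_n\le\limsup\big(\kappa_n(G)+\kappa_n(G')\big).
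\]
By Lemma~\ref{l:ent}, Theorem~\ref{t:lines} applies, and \eqref{e:O} holds for the limit.

Let the new weights in Lemma~\ref{l:per} be an independent copy of the old ones. The density of $\mu_{\wh w'}$ with respect to $\mu_{w'}$ is at most $\exp(2\sum_{E(B)}|w_e-\wh w_e|)$, which is tight for fixed $a$. Therefore
\begin{equation}\label{e:q}
\lim_{R\to\infty}\limsup\PP(q<1/2)=0\qquad\text{for every }a.
\end{equation}

\smallskip
\noindent\emph{Step 2: approximate additivity.} Along a further subsequence, for each $k$ the average over $x$ of
\[
4^{-k}\big(\cV_{E(x+\La_{2^k})}(F)+\cV_{E(x+\La_{2^k})}(F')\big)
\]
converges to a limit $I(k)\le C$. By subadditivity, $I$ is nonincreasing.

Fix $\ep\in(0,1)$. By \eqref{e:HL}, there is $T$ such that, eventually,
\begin{equation}\label{e:T}
\PP\Big(\max_{a\le\ell^{1/4}}\max\big(K_w(x,a),K_{w'}(x,a)\big)>T\Big)\le\ep.
\end{equation}
Put
\[
\theta=\tfrac12\PP\big(N(0,\ep)>8T+18\big),\qquad \eta=\ep\theta,
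\]
and choose $k$ with $I(k)-\inf I<\eta$.

Let $a>2^k$ be a power of two, and let $B=x+\La_a$. Let $\cG$ be generated by $x$, $y$ and all the weights off $E(B)$. Split $B$ into boxes $B_i$ of side $2^k$, and apply \eqref{e:dec} to $\Delta$. Call the remainder $\Gamma$. By \eqref{e:es}, applied to $F$ and to $F'$, eventually
\begin{equation}\label{e:res}
\EE\Gamma^2\le2\eta a^2.
\end{equation}
With hats denoting the resampled quantities,
\[
\Delta-\wh\Delta=aS+\Gamma-\wh\Gamma,\qquad S=\frac1a\sum_i(Y_i-\wh Y_i).
\]
Given $\cG$, the terms of $S$ are independent and centred, and $v:=\Var(S\mid\cG)\le C$. They also satisfy $|Y_i-\wh Y_i|\le2\sum_{E(B_i)}|w_e-\wh w_e|$. These bounds are square-integrable, with a law depending only on $k$ and on that of $\xi$, so Lindeberg's condition holds uniformly. Hence there is $a_0$, independent of $\ell$ and $L$, such that for $a\ge a_0$
\begin{equation}\label{e:gauss}
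\PP(S>8T+18\mid\cG)\ge\theta\qquad\text{on }\{v\ge\ep\}.
\end{equation}
We also take $a_0$ so large that $C\log a+\log2\le a$ for $a\ge a_0$, with the constant of Lemma~\ref{l:per}.

\smallskip
\noindent\emph{Step 3: choice of the scale.} Take $J\ge1/\eta$, and powers of two $a_0\le a_1<\dots<a_J$ that grow so fast that
\[
\PP\Big(2\sum_{e\in E(x+\La_{a_j})}|w_e|>a_{j+1}\Big)\le\eta,\qquad 1\le j<J.
\]
Write $K_j=K_w(x,a_j)$ and $K_j'=K_{w'}(x,a_j)$. Let $\cA_j$ be the event that, once the weights on $E(x+\La_{a_j})$ are set to zero, $K_i$ and $K_i'$ are at most $T+1$ for all $i>j$. This event does not depend on those weights.

Outside an event of probability $\eta$, setting those weights to zero changes $K_i$ and $K_i'$ by at most $1$ for all $i>j$. Together with \eqref{e:T}, this gives $\PP(\cA_j^c)\le\ep+\eta$. It also gives
\[
\PP(\cA_j,\,K_j>T+2)\le\eta+\PP\big(K_j>T+2,\ K_i\le T+2\text{ for all }i>j\big).
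\]
The events on the right are disjoint as $j$ varies, and the same holds for $K'$. So, along a subsequence, there is one $j$ with
\begin{equation}\label{e:K}
\PP(\cA_j,\,K_j>T+2)+\PP(\cA_j,\,K'_j>T+2)\le4\eta.
\end{equation}
We fix $a=a_j$. Since $\cA_j\in\cG$, the bound \eqref{e:K} remains true with $K_{\wh w}(x,a)$ in place of $K_j$.

\smallskip
\noindent\emph{Step 4: conclusion.} By \eqref{e:q}, we can choose $R$ so that eventually $\PP(q<1/2)\le\eta$. Lemma~\ref{l:per} and \eqref{e:K} then give
\[
\PP\big(\cA_j,\ \Delta-\wh\Delta>(8T+17)a\big)\le5\eta.
\]
By \eqref{e:res}, $\PP(|\Gamma-\wh\Gamma|>a)\le4\eta$. Combining these bounds with \eqref{e:gauss},
\[
\theta\,\PP(\cA_j,\,v\ge\ep)\le\PP(\cA_j,\,S>8T+18)\le9\eta=9\ep\theta.
\]
Thus $\PP(v\ge\ep)\le11\ep$, and so $\EE v\le C\ep$. The average of $a^{-2}\cV_{E(B)}(\Delta)$ over $x$ and $y$ equals $\EE v/2+a^{-2}\EE\Gamma^2$, and is therefore at most $C\ep$.

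Finally, tile $\La$ by boxes $x+\La_a$ with $x$ admissible, leaving out $O(\ell^{3/2})$ edges, and average over the $a^2$ offsets. Subadditivity gives $\delta(\ell,L)\le C\ep+o(1)$. As $\ep$ is arbitrary, the proposition follows.
\end{proof}

\subsection{End of the proof}

Let $\varphi_\ell$ be the conditional expectation of $F'-\EE F'$ given the weights on $E(\La_\ell)$, and put $\sigma_\ell^2=\ell^{-2}\EE\varphi_\ell^2$. For a translate $\La$ of $\La_\ell$, write $\varphi_\ell(\La)$ for the same function of the weights on $E(\La)$. Averaging over the remaining weights of $G'$, Jensen's inequality gives
\[
\cV_{E(\La)}\big(F_L-\varphi_\ell(\La)\big)\le\cV_{E(\La)}(\Delta).
\]
Tile $G_L$ by translates of $\La_\ell$, leaving out $O(\ell L)$ edges. For a suitable offset, \eqref{e:es} yields
\[
\Var\Big(F_L-\sum_{\text{tiles }\La}\varphi_\ell(\La)\Big)\le L^2\delta(\ell,L)+C\ell L.
\]
By Proposition~\ref{p:dec}, $\delta(\ell):=\limsup_L\delta(\ell,L)$ tends to zero as $\ell\to\infty$.

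For fixed $\ell$, the variables $\varphi_\ell(\La)$ are independent and identically distributed. So $L^{-1}\sum\varphi_\ell(\La)$ converges in law to $N(0,\sigma_\ell^2)$, and its variance converges to $\sigma_\ell^2$. In particular,
\[
\limsup_L\big|L^{-1}\Var(F_L)^{1/2}-\sigma_\ell\big|\le\delta(\ell)^{1/2}.
\]
It follows that $\sigma_\ell$ converges to a finite limit $\sigma$, and that both convergences in Theorem~\ref{t:main} hold. The sequence $\sigma_\ell$ is the same for the square and for the torus.

It remains to show that $\sigma>0$. Let $F^e$ be obtained from $F_L$ by replacing $w_e$ with an independent copy $\xi'$. Changing $w_e$ by $t$ multiplies $p_e=\mu_w(e\in M)$ by at least $e^{-|t|}$. Hence
\[
2\,\Cov(F_L,w_e)=\EE\big[(w_e-\xi')(F_L-F^e)\big]\ge\EE\big[p_e\,|w_e-\xi'|\,(1-e^{-|w_e-\xi'|})\big].
\]
Since $\xi$ is not constant, $\inf_z\EE[|z-\xi'|(1-e^{-|z-\xi'|})]>0$, and so $\Cov(F_L,w_e)\ge c\,\EE p_e$. We have $\sum_ep_e=L^2/2$, and there are at most $2L^2$ edges. The inequalities of Bessel and Cauchy--Schwarz give
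\[
\Var(F_L)\ge\frac1{\Var(\xi)}\sum_e\Cov(F_L,w_e)^2\ge cL^2.
\]
This completes the proof of Theorem~\ref{t:main}. \qed

\section{A remark on the role of the geometry}\label{s:rem}

A cycle of length $2n$ has two covers. Its free energy is $\log(e^{A}+e^{A'})$, where $A$ and $A'$ are independent sums of $n$ weights. After division by $\sqrt n$, it converges to the maximum of two independent Gaussian variables. The obstruction is a single line that occupies a positive fraction of the graph.

We have not excluded such a line in the plane. What the proof shows is that it does not affect the fluctuations. However long it stays in a box of side $a$, it enters and leaves at points at distance $O(a)$, so it can be cut at a cost $O(a)$.

The argument gives no rate of convergence. It uses positive temperature in Theorem~\ref{t:lines} and in \eqref{e:q}, and it uses the flatness of the boundary in Lemma~\ref{l:ent}. It therefore does not settle the corresponding questions for the ground state, for regions with frozen parts such as the Aztec diamond, or in higher dimensions.

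\section{Appendix: Proof of Theorem \ref{t:lines}}

\noindent\emph{Step 1: swapping.} Swap each line independently with probability $1/2$. The new triple is translation invariant and has the same lines. We check that it still satisfies $H_n=o(n^2)$.

The symmetric difference of two patterns on $\La_n$ consists of cycles and of at most $2n$ paths joining outward edges. Call two pairs of patterns equivalent if they differ by swapping some of these paths. Given the weights, $Q_n$ is uniform on each equivalence class, and a class has at most $2^{2n}$ elements. Swapping lines does not change the class. By the chain rule, it increases $H_n$ by at most $2n\log2$.

From now on $(w,M,M')$ denotes the new triple.

\smallskip
\noindent\emph{Step 2: local modifications.} This is the usual passage from the variational principle to the Gibbs property \cite{LR}. Fix $R$, and tile $\La_n$ by $(n/R)^2$ translates of $\La_R$. Under $Q_n$, condition on the weights and on all edges that are inner to no tile. The inner parts of the tiles are then independent. Each follows the product of two dimer measures, determined by the weights and the outward edges of that tile.

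Let $\theta_R$ be the mean relative entropy, with respect to this product, of the true conditional law of the inner part of a tile given its weights and outward edges. The chain rule, superadditivity with respect to product measures, and convexity give $H_n\ge(n/R)^2\theta_R$. Hence $\theta_R=0$ for every $R$.

Letting $R\to\infty$, we find that in any box, given the weights and all the other edges, every compatible pair of inner configurations has positive probability. Consequently, \emph{an almost sure property of $(M,M')$ almost surely holds for all its modifications in finite boxes.}

\smallskip
\noindent\emph{Step 3: no freezing.} By the ergodic theorem for the translations in $2\ZZ^2$, the four types of dimers of $M$ have frequencies. Almost surely, a type of frequency zero does not occur at all.

Suppose that, with probability $p>0$, one vertical type and one horizontal type are both absent. We may assume that these are $S$ and $W$, after dividing $p$ by four. Let $\mathcal E_n$ be the set of patterns on $\La_n$ that use only the types $N$ and $E$. The edges of these types form disjoint staircase paths, so such a pattern is determined by its outward edges, and $|\mathcal E_n|\le2^{4n}$. By \eqref{e:max}, the total weight of $\mathcal E_n$ is at most $e^{o(n^2)}$ with probability tending to one.

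On the other hand, take $n$ even and cover each $2\times2$ block separately. The arithmetic--geometric mean inequality and the law of large numbers give
\[
\log Z^*_{\La_n}\ge\tfrac14n^2\log2-o(n^2)
\]
with probability tending to one. So $\nu_{\La_n}(\mathcal E_n)\le e^{-cn^2}$ on a set of weights of probability tending to one. The entropy inequality then gives $H_n\ge cpn^2/2-\log2$ for large even $n$, which is a contradiction.

By (H3), the mean gradient $s$ of the height function $h$ of $M$ therefore satisfies $|s_1|+|s_2|<2$ almost surely. Since $h$ is Lipschitz, the ergodic theorem shows that $h(f)=\langle s,f\rangle+o(\|f\|)$. By (H2), as the box increases to $\ZZ^2$,
\begin{equation}\label{e:room}
h^+(f)-h(f)\to\infty\qquad\text{for every face }f.
\end{equation}

\smallskip
\noindent\emph{Step 4: the lines are ordered.} The lines cut the plane into regions. These are the vertices of a tree whose edges are the lines. We claim that almost surely no region borders three lines.

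Otherwise, for some $r$, with positive probability the box $\La_r$ contains a \emph{tripod}, that is, a topological tree inside one region whose three leaves lie on three different lines. Choose one tripod in each of the $(n/r)^2$ tiles of $\La_n$ that contains one, and let $t$ be their number. Then $\EE t$ is of order $n^2$.

These tripods and the $m\le2n$ lines that meet $\La_n$ form a simple bipartite planar graph with $3t$ edges. Euler's formula gives $3t\le2(t+m)$, so $t\le4n$. This is a contradiction for large $n$.

The tree of regions is thus a path. In particular, almost surely,
\begin{equation}\label{e:sep}
\text{among any three lines, one separates the other two.}
\end{equation}

\smallskip
\noindent\emph{Step 5: conclusion.} Let $h'$ be the height function of $M'$, and put $D=(h-h')/4$. This integer-valued function changes by $\pm1$ across the components of $M\triangle M'$, and does not change across other edges. It is constant along each side of a line. Call the larger of the two values the \emph{level} of the line. Swapping a line exchanges its upper and lower sides.

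Suppose that there are at least three lines with positive probability. Then some box meets at least three lines with positive probability. The finitely many lines that meet it cut the plane into regions, which can be coloured alternately dark and light. With positive conditional probability, the swaps of Step 1 made the dark side of each of these lines the upper one. Faces beside a line are enclosed by no cycle, and any line separating two points of the box meets the box. So these lines then all have the same level. Thus, with positive probability, there are three lines $\gamma_1,\gamma_2,\gamma_3$ of a common level $j$.

Take a box $B$ that contains an edge of each of them. By \eqref{e:room}, we can replace $h$ by $h^+$ in a larger box so that the new function $\wh D$ satisfies
\[
\wh D\ge D\ \text{ everywhere},\qquad \wh D\ge j\ \text{ on all faces touching }B,
\]
while $\wh D=D$ on all but finitely many faces. One connected component $\mathcal C$ of the set of faces $\{\wh D\ge j\}$ then contains the upper sides of all three $\gamma_i$.

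The six infinite tails of the $\gamma_i$ are unaffected by the modification. They therefore belong to at least three distinct lines of the modified pair. Each of these lines has level $j$ and borders $\mathcal C$. A path of faces in $\mathcal C$ cannot cross such a line, because $\wh D=j-1$ on its lower side. Hence none of the three separates the other two.

The modified pair thus violates \eqref{e:sep}, which is impossible by Step 2. So there are almost surely at most two lines. \qed

\begin{thebibliography}{99}

\bibitem{AW} M. Aizenman and J. Wehr, Rounding effects of quenched randomness on first-order phase transitions. \emph{Comm. Math. Phys.} 130 (1990), 489--528.

\bibitem{BPZ} A. Bufetov, L. Petrov and P. Zografos, Domino tilings of the Aztec diamond in random environment and Schur generating functions. Preprint (2025).

\bibitem{BK} R. M. Burton and M. Keane, Density and uniqueness in percolation. \emph{Comm. Math. Phys.} 121 (1989), 501--505.

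\bibitem{Ch} S. Chatterjee, On the decay of correlations in the random field Ising model. \emph{Comm. Math. Phys.} 362 (2018), 253--267.

\bibitem{CKP} H. Cohn, R. Kenyon and J. Propp, A variational principle for domino tilings. \emph{J. Amer. Math. Soc.} 14 (2001), 297--346.

\bibitem{DK} P. S. Dey and K. Krishnan, Disordered monomer-dimer model on cylinder graphs. \emph{J. Stat. Phys.} 190 (2023).

\bibitem{DVP} M. Duits and R. Van Peski, The Gamma-disordered Aztec diamond. Preprint (2025).

\bibitem{ES} B. Efron and C. Stein, The jackknife estimate of variance. \emph{Ann. Statist.} 9 (1981), 586--596.

\bibitem{HL} O. J. Heilmann and E. H. Lieb, Theory of monomer-dimer systems. \emph{Comm. Math. Phys.} 25 (1972), 190--232.

\bibitem{Kas} P. W. Kasteleyn, The statistics of dimers on a lattice. \emph{Physica} 27 (1961), 1209--1225.

\bibitem{KR} K. Krishnan and G. Ray, Uniqueness and CLTs for ground states of the disordered monomer-dimer model on $\ZZ^d$. Preprint (2024).

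\bibitem{Kuo} E. H. Kuo, Applications of graphical condensation for enumerating matchings and tilings. \emph{Theoret. Comput. Sci.} 319 (2004), 29--57.

\bibitem{LS} W.-K. Lam and A. Sen, Central limit theorem in disordered monomer-dimer model. Preprint (2022).

\bibitem{LR} O. E. Lanford and D. Ruelle, Observables at infinity and states with short range correlations in statistical mechanics. \emph{Comm. Math. Phys.} 13 (1969), 194--215.

\bibitem{MT} Q. Moulard and F. Toninelli, Dimers with layered disorder. Preprint (2025).

\bibitem{Sh} S. Sheffield, Random surfaces. \emph{Ast\'erisque} 304 (2005).

\bibitem{Su} Z.-Y. Su, A boundary comparison method for Gaussian fluctuations in planar Euclidean optimization. arXiv:2611.31241 (2026).

\bibitem{Th} W. P. Thurston, Conway's tiling groups. \emph{Amer. Math. Monthly} 97 (1990), 757--773.

\bibitem{ZLH} C. Zeng, P. L. Leath and T. Hwa, Thermodynamics of mesoscopic vortex systems in $1+1$ dimensions. \emph{Phys. Rev. Lett.} 83 (1999), 4860--4863.

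\end{thebibliography}

\end{document}
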